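\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,url}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\KL}{KL}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\O{\mathcal O}
\def\Hom{\mathcal Hom}
\def\db{\bar\partial}

\begin{document}

\title[Stability along isomonodromic deformations]{Stability along isomonodromic deformations\\ in rank proportional to the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the general isomonodromic deformation of a stable logarithmic connection of rank $r$ on a curve of genus $g$ has a stable underlying bundle, as soon as $r\le cg$ for an absolute constant $c>0$. The statement fails in rank $g+3$. Semistability was previously known for $r<2\sqrt{g+1}$. The proof uses the entropy of a random walk on a hyperbolic surface.
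\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective complex curve of genus $g\ge2$, and let $D$ be a set of $n\ge0$ points of $X$. Let $(E,\nabla)$ be a logarithmic connection of rank $r$ on $X$, with poles in $D$. Moving the pointed curve while keeping the monodromy fixed produces the universal isomonodromic deformation
$$t\mapsto(X_t,D_t,E_t,\nabla_t),$$
parametrized by the Teichm\"uller space $T_{g,n}$ (see \cite{Heu2,LL}). These deformations are the leaves of the isomonodromic foliation.

A leaf is expected to be in general position in the moduli space of connections, and one would like to know the exceptions. Diarra and Loray \cite{DL} classified the exceptional leaves in rank $2$ that are obtained by pulling back along ramified covers. In higher rank, a basic test of general position concerns the bundle $E_t$: {\it can a whole leaf stay inside the locus where this bundle is not stable?}

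For irreducible connections the answer is negative in rank $2$. It is positive in some very large ranks, again because of ramified covers. Here we show that, among stable logarithmic connections, the smallest rank in which such a leaf exists grows linearly with $g$.

\section{Known results on stability along leaves}\label{SecKnown}

\subsection{}In {\bf rank two}, Heu \cite{Heu1} proved that the bundle underlying an irreducible trace-free connection becomes maximally stable along the isomonodromic deformation. This extends a result of Bolibruch in genus $0$.

\subsection{}For {\bf arbitrary rank}, Biswas, Heu and Hurtubise \cite{BHH} computed the obstruction for a subbundle to follow the deformation, and stated that $E_t$ is generically stable whenever $\nabla$ is irreducible. Landesman and Litt \cite[\S1.3]{LL} found counterexamples, which come from the Kodaira--Parshin families of ramified covers. They also proved that $E_t$ is generically semistable, in the parabolic sense, when
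$$r<2\sqrt{g+1}.$$
To our knowledge this is the best bound in the literature. It implies that a local system of such rank which underlies a polarizable variation of Hodge structure on an analytically general curve is unitary \cite[Theorem 1.2.12]{LL}, a key step of \cite{LL2}.

\subsection{}The {\bf square root} has a precise origin. The obstruction lies in a group $H^1(X,\Hom(Q,F))$, where $Q$ and $F$ are semistable subquotients of $E$. In \cite{LL}, Clifford's theorem shows that it is non-zero when the rank of $\Hom(Q,F)$ is at most $g$. As we recall in Remark \ref{RemSharp}, this is sharp if one knows only the rank and the slope of that bundle. To go further one must use its tensor structure, so as to replace the product $\rk Q\cdot\rk F$ by the sum $\rk Q+\rk F$.

\subsection{}Our argument is {\bf analytic}, and has two antecedents. Markovi\'c and To\v si\'c \cite{MT} used a spectral gap on finite covers of a surface to study a related infinitesimal problem, the Putman--Wieland property. Erschler and Karlsson \cite{EK}, and Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}, used entropy increments of random walks to bound gradients of harmonic functions. We run such a walk on the total space of $Q\oplus F$, whose fibres have the required dimension.

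\section{Results}\label{SecResults}

A {\it parabolic structure} on a bundle is a flag in the fibre at each point of $D$, with real weights in $[0,1)$ that increase as the subspaces decrease. The degree of a parabolic bundle is the usual degree plus the sum of the weights counted with multiplicity, and $\mu$ denotes degree divided by rank. Subbundles and quotients carry the induced structures. We write $\Hom(Q,F)$ for the locally free sheaf of morphisms which, at each point of $D$ and for each $\alpha$, send the subspace of weight $\ge\alpha$ into the subspace of weight $\ge\alpha$. Ordinary bundles are the case where all weights are zero.

A {\it parabolic connection} is a logarithmic connection with a parabolic structure whose flags are preserved by the residues. These flags follow the isomonodromic deformation. The connection is {\it stable} if $\mu(F)<\mu(E)$ for all proper non-zero $\nabla$-invariant subbundles $F$, and {\it semistable} if $\mu(F)\le\mu(E)$ for all of them. Both properties are constant along a leaf. Irreducible connections are stable for any choice of weights.

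\subsection{The main theorem}

\begin{thm}\label{ThmMain}
There is an absolute constant $c>0$ with the following property. Let $(E,\nabla)$ be a stable (resp. semistable) parabolic connection of rank
$$r\le cg$$
on a curve of genus $g$, with any number of poles. Then the parabolic bundle $E_t$ is stable (resp. semistable) for all $t$ outside a proper closed analytic subset $Y\subset T_{g,n}$.

Moreover, there is a non-empty open set $\mathcal U\subset T_{g,n}$, independent of the connection, in which $Y$ has codimension at least $2cg$.
\end{thm}

In particular, the general isomonodromic deformation of an irreducible connection of rank at most $cg$ lives on a stable vector bundle. We have not computed $c$, and the theorem says nothing for $g<1/c$.

\subsection{The order of magnitude is optimal}\label{SecExample}

Choose a homomorphism $u:\pi_1(X)\to\C^{g+2}$ whose image spans $\C^{g+2}$, and let $\gamma\in\pi_1(X)$ act on $\C^{g+2}\oplus\C$ by $(h,s)\mapsto(h+s\,u(\gamma),s)$. The corresponding flat bundle is an extension
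$$0\to\O^{g+2}\to E^0\to\O\to0.$$
Fix a point $x$ and a line $\ell\subset E^0_x$ that is not contained in $\C^{g+2}$. Let $E\supset E^0$ be the sheaf of sections having at most a simple pole at $x$, with polar part in $\ell$. The connection is logarithmic on $E$, and $\deg E=1$. Proper invariant subbundles come from subspaces of $\C^{g+2}$ and have degree $0$. So $(E,\nabla)$ is a stable connection of rank $g+3$, with all weights zero.

On any curve $X_t$, the extension class lies in $H\otimes H^1(X_t,\O)$ for some $H\subset\C^{g+2}$ of dimension $g$. Hence $E^0_t=E'\oplus\O^2$, with $E'$ of rank $g+1$ and degree $0$. Adding a suitable copy of $\O$ to $E'$ gives a subbundle of rank $g+2$ and degree $0$ whose fibre contains $\ell$. Its saturation in $E_t$ has degree $1$. Therefore {\it $E_t$ is unstable for every $t$, and Theorem \ref{ThmMain} fails in rank $g+3$.}

This example has reducible monodromy. We do not know whether a linear bound is also optimal among irreducible connections.

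\subsection{Cup products}

Theorem \ref{ThmMain} rests on a statement in which no connection appears.

\begin{thm}\label{ThmCup}
There are an absolute constant $c>0$ and, for all $g\ge1/c$ and $n\ge0$, a non-empty open set $\mathcal U\subset T_{g,n}$ with the following property. Let $(X,D)\in\mathcal U$, and let $Q,F$ be stable parabolic bundles on $(X,D)$ such that
$$\mu(F)\le\mu(Q)\quad\text{and}\quad\rk Q+\rk F\le cg.$$
Then for every line bundle $\Lambda$ and every non-zero morphism $\theta:\Lambda\to\Hom(Q,F)$, the map
$$\theta_*:H^1(X,\Lambda)\to H^1(X,\Hom(Q,F))$$
has rank at least $3cg$.
\end{thm}

The bundle $\Hom(Q,F)$ may here have rank of order $g^2$.

\subsection{Complements}\label{SecComplements}

The next three statements, with the same constant $c$, are proved in section \ref{SecProofComplements}. The first says that stability holds with a margin proportional to the genus, as it does in Heu's theorem.

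\begin{cor}\label{CorSegre}
Let $(E,\nabla)$ be an irreducible logarithmic connection of rank $r\le cg$. For $t$ outside a proper closed analytic subset of $T_{g,n}$, every subbundle $F\subset E_t$ of rank $k$, with $0<k<r$, satisfies
$$k\deg E_t-r\deg F\ \ge\ cg.$$
\end{cor}

\begin{cor}\label{CorVHS}
Let $\mathbb V$ be a non-unitary local system of rank at most $cg$ on $X\setminus D$. The points $t\in T_{g,n}$ at which $\mathbb V$ underlies a polarizable complex variation of Hodge structure on $X_t\setminus D_t$ lie in a proper closed analytic subset.
\end{cor}

\begin{cor}\label{CorGeneral}
There is a dense Zariski open subset of $M_g$ on whose curves the following holds. For all stable vector bundles $Q,F$ with $\mu(F)\le\mu(Q)$ and $\rk Q+\rk F\le cg$, the bundle $\Hom(F,Q)\otimes K_X$ is generically generated by its global sections.
\end{cor}

\begin{remark}\label{RemSharp}
Theorem \ref{ThmCup} and Corollary \ref{CorGeneral} fail on every curve for $Q=\O$ and $\rk F=g+1$. Take $\deg\Lambda=-1$, and let $F$ be the tautological extension of $H^1(\Lambda)\otimes\O$ by $\Lambda$. Then $H^1(\Lambda)\to H^1(F)$ is zero and $H^0(F)=0$. A subbundle containing $\Lambda$ has negative degree. Any other subbundle injects into a trivial bundle and has no sections, so it too has negative degree. Since $\deg F=-1$, the bundle $F$ is stable.
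\end{remark}

\section{A random walk on the total space}\label{SecWalk}

We show in this section that a section of finite energy is almost flat on a large circle around most points of a well chosen curve. Curves carry their hyperbolic metric, of area $|X|=4\pi(g-1)$, and $B(p,R)$ is the ball of centre $p$ and radius $R$.

\subsection{Choice of the curve}
We use the following known fact.

\begin{lemma}\label{LemCurves}
There are $\ell_0,\lambda_0>0$ such that, for every $R$ and all $g$ large enough in terms of $R$, some closed hyperbolic surface $X$ of genus $g$ satisfies:
\begin{enumerate}
\item its systole is $>\ell_0$ and the first non-zero eigenvalue of its Laplacian is $>\lambda_0$;
\item the points of injectivity radius $\le R+2$ have total area $<|X|/100$.
\end{enumerate}
These conditions are open.
\end{lemma}

\begin{proof}
Take $X$ at random for the Weil--Petersson volume. By Mirzakhani \cite[\S4]{Mir}, the systole is $\le\ell_0$ with probability $O(\ell_0^2)$, uniformly in $g$. By the same reference, the Cheeger constant, hence the first eigenvalue, is bounded below with probability tending to $1$. Condition (2) also holds with probability tending to $1$, by Benjamini--Schramm convergence to the hyperbolic plane \cite{Mir,Monk}.
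\end{proof}

From now on $X$ satisfies (1), and $C$ denotes various constants depending only on $\ell_0$ and $\lambda_0$. Let $Z\subset X$ be a finite set. Let $Q$ and $F$ be flat unitary bundles on $X\setminus Z$, and put
$$r=\rk Q+\rk F,\qquad W=Q^*\otimes F.$$
We write $|\cdot|$ for the Hilbert--Schmidt norm on the fibres of $W$, and $\|\cdot\|$ for $L^2$-norms with respect to area. In this section and the next, $\nabla$ is the flat connection of $W$.

\begin{prop}\label{PropCircle}
For every $\varepsilon>0$ there are an integer $R\ge3$ and a number $c>0$ with the following property. Assume that $g\ge1/c$, that $r\le cg$, that $X$ satisfies (1) and (2), and that $Z$ lies in the union of two balls of radius $1$. Then there is a set $G\subset X$ of area at least $|X|/2$ such that, for each $p\in G$:
\begin{itemize}
\item the ball $B(p,R+2)$ is embedded and disjoint from $Z$;
\item for every smooth bounded section $\psi$ of $W$ with $\|\nabla\psi\|<\infty$, there are a flat section $w$ over this ball and a circle of centre $p$, of radius in $[R-1,R+1]$, on which the mean of $|\psi-w|$ is at most $\varepsilon\|\nabla\psi\|$.
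\end{itemize}
\end{prop}

It is essential that $G$ does not depend on $\psi$. The proof occupies the rest of the section.

\subsection{The averaging operator}

A {\it step} from $x$ is the projection $\sigma$ of the geodesic segment joining a lift of $x$ to a uniformly distributed point of the unit ball around that lift. We denote its end point by $y$, parallel transport along it by $\tau_\sigma$, and expectation over steps from $x$ by $\E_\sigma$. Almost every step avoids $Z$. When $x$ is uniformly distributed, the law of $\sigma$ is invariant under reversal. Thus
$$A\varphi(x)=\E_\sigma\,\tau_\sigma^{-1}\varphi(y)$$
defines a self-adjoint contraction of $L^2(W)$.

Let $a_m(x,y)$ be the density, with respect to area, of the position after $m$ steps from $x$. The systole bound gives $a_1\le C$. On functions, averaging multiplies a Laplace eigenfunction of eigenvalue $\lambda$ by the mean $h(\lambda)$ of the corresponding spherical function over the unit ball. The function $h$ is continuous, tends to $0$ at infinity, and satisfies $|h(\lambda)|<1$ for $\lambda>0$. So there is $0<\kappa<1$, depending only on $\lambda_0$, such that
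\begin{equation}\label{EqMixing}
a_m(x,y)\le\frac1{|X|}+C\kappa^m\qquad(m\ge1).
\end{equation}
Fix $m_0\le C\log g$ such that $a_m\le2/|X|$ for all $m\ge m_0$.

The {\it local variance} of a section $\varphi$ at $x$ is
$$V_x(\varphi)=\E_\sigma\left|\tau_\sigma^{-1}\varphi(y)-A\varphi(x)\right|^2.$$
Its square root is a seminorm in $\varphi$. We have $|A^m\varphi(x)|^2\le\int a_m(x,y)|\varphi(y)|^2dy$, and so (\ref{EqMixing}) gives
\begin{equation}\label{EqShort}
V_x(A^m\varphi)\le\left(\frac1{|X|}+C\kappa^m\right)\|\varphi\|^2.
\end{equation}
This estimate is not summable over $m$. The next lemma replaces it for $m\ge m_0$.

\subsection{Entropy}

\begin{lemma}\label{LemEntropy}
There are functions $I_m\ge0$ on $X\setminus Z$, for $m\ge m_0$, such that
$$\sum_{m\ge m_0}\frac1{|X|}\int_XI_m\ \le\ r+1$$
and, for all $x$ and all $\varphi\in L^2(W)$,
$$V_x(A^m\varphi)\le\frac{512}{|X|}\,I_m(x)\,\|\varphi\|^2.$$
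\end{lemma}

\begin{proof}
Let $\mathcal M$ be the total space of $Q\oplus F$. Give it the probability measure $\pi$ which is normalized area on the base and the standard complex Gaussian measure on each fibre. A step $\sigma$ sends $z=(x,u)$ to $\sigma z=(y,\tau_\sigma u)$. This defines a Markov chain on $\mathcal M$ preserving $\pi$.

Starting from $z$, perform $m$ steps, reaching a point $(x',u')$. Then replace $u'$ by
$$\tfrac12u'+\tfrac{\sqrt3}2\,\xi,$$
where $\xi$ is an independent standard Gaussian vector of the fibre. Let $\nu_m(z)$ be the law of the resulting point of $\mathcal M$. By construction,
\begin{equation}\label{EqMarkov}
\nu_{m+1}(z)=\E_\sigma\,\nu_m(\sigma z).
\end{equation}

We first define $I_m$. Write $\KL(\nu\,|\,\nu')=\int\log(d\nu/d\nu')\,d\nu\ge0$ for relative entropy, and put
$$S_m=\int_{\mathcal M}\KL(\nu_m(z)\,|\,\pi)\,d\pi(z).$$
Let us bound $S_{m_0}$ with the chain rule. The base contributes at most $\log2$, by the choice of $m_0$. In a fibre, the Gaussian law of mean $u'/2$ and covariance $3/4$ has relative entropy
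$$r\left(\log\tfrac43-\tfrac14\right)+\tfrac14|u'|^2$$
with respect to the standard one. Here $|u'|=|u|$, and $|u|^2$ has mean $r$. By convexity of relative entropy,
$$S_{m_0}\le\log2+r\log\tfrac43\le r+1.$$
Identity (\ref{EqMarkov}) gives
$$\E_\sigma\KL(\nu_m(\sigma z)\,|\,\pi)=\KL(\nu_{m+1}(z)\,|\,\pi)+\E_\sigma\KL(\nu_m(\sigma z)\,|\,\nu_{m+1}(z)).$$
Let $\E_u$ denote Gaussian expectation over the fibre at $x$, and define
$$I_m(x)=\E_\sigma\E_u\KL(\nu_m(\sigma z)\,|\,\nu_{m+1}(z)),\qquad z=(x,u).$$
Since $\pi$ is invariant, the mean of $I_m$ over $X$ is $S_m-S_{m+1}$. These means telescope, which proves the first assertion.

Now let $\varphi$ be a section of $W$. Write $u=(v,w)\in Q_x\oplus F_x$ and consider the function
$$f(x,u)=\langle\varphi(x)v,w\rangle$$
on $\mathcal M$. The two components of the noise $\xi$ are independent and centred, so
$$\int f\,d\nu_m(x,u)=\tfrac14\langle A^m\varphi(x)v,w\rangle.$$
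Fix a step $\sigma$ from $x$. Put $\nu=\nu_m(\sigma z)$, $\nu'=\nu_{m+1}(z)$ and
$$M_\sigma=\tau_\sigma^{-1}A^m\varphi(y)-A^{m+1}\varphi(x)\in W_x.$$
Then $\int f\,d(\nu-\nu')=\frac14\langle M_\sigma v,w\rangle$. By Cauchy--Schwarz and the inequality $\int(\sqrt{d\nu}-\sqrt{d\nu'})^2\le\KL(\nu\,|\,\nu')$, we obtain
\begin{equation}\label{EqHellinger}
\tfrac14|\langle M_\sigma v,w\rangle|\le\KL(\nu\,|\,\nu')^{1/2}\left(2\int|f|^2d(\nu+\nu')\right)^{1/2}.
\end{equation}

We take the expectation $\E_u$ of both sides. When $u$ is a standard Gaussian vector, the final vector of the process is again standard Gaussian, conditionally on the steps. Since $\E_u|f(x,u)|^2=|\varphi(x)|^2$, and $a_m,a_{m+1}\le2/|X|$, it follows that
$$\E_u\int|f|^2d(\nu+\nu')\le\frac4{|X|}\|\varphi\|^2.$$
On the left, the variable $\zeta=\langle M_\sigma v,w\rangle$ satisfies
$$\E_u|\zeta|^2=|M_\sigma|^2,\qquad\E_u|\zeta|^4=2\,\E_u|M_\sigma v|^4\le4|M_\sigma|^4.$$
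H\"older's inequality then gives $\E_u|\zeta|\ge|M_\sigma|/2$, {\it with no dependence on the ranks}. Applying Cauchy--Schwarz to the right side of (\ref{EqHellinger}), we get
$$\frac{|M_\sigma|^2}{64}\le\E_u\KL(\nu\,|\,\nu')\cdot\frac8{|X|}\|\varphi\|^2.$$
Finally $V_x(A^m\varphi)=\E_\sigma|M_\sigma|^2$, and the second assertion follows.
\end{proof}

\subsection{Smoothing a section of finite energy}

\begin{lemma}\label{LemSmoothing}
For every integer $R\ge1$ there is a function $K:X\setminus Z\to[0,\infty]$ with
$$\frac1{|X|}\int_XK\ \le\ C\left(\kappa^R+\frac{r+\log g}g\right)$$
such that every smooth bounded section $\psi$ of $W$ of finite energy satisfies
$$V_x(A^{2R}\psi)\le K(x)\|\nabla\psi\|^2\quad\text{whenever }K(x)<\infty,$$
and
$$\|\psi-A^{2R}\psi\|^2\le R\,\|\nabla\psi\|^2.$$
\end{lemma}

\begin{proof}
Put $K_m=|X|^{-1}+C\kappa^m$ for $m<m_0$, and $K_m=512\,I_m/|X|$ for $m\ge m_0$. By (\ref{EqShort}) and Lemma \ref{LemEntropy},
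$$V_x(A^m\varphi)\le K_m(x)\|\varphi\|^2$$
for all $\varphi$, and $K=\sum_{m\ge R}K_m$ has the stated mean.

Steps have length at most $1$, and the geodesic flow preserves the Liouville measure. Integrating $\nabla\psi$ along steps therefore gives
\begin{equation}\label{EqEnergy}
\begin{split}
\langle(1-A^2)\psi,\psi\rangle&\le2\langle(1-A)\psi,\psi\rangle\\
&=\int_X\E_\sigma\left|\tau_\sigma^{-1}\psi(y)-\psi(x)\right|^2dx\le\|\nabla\psi\|^2.
\end{split}
\end{equation}
The last claim follows from $(1-A^{2R})^2\le1-A^{2R}\le R(1-A^2)$.

Next, set $\varphi_m=A^m(1-A^2)\psi$. The spectral theorem and (\ref{EqEnergy}) give
$$\sum_{m\ge0}\|\varphi_m\|^2\le\langle(1-A^2)\psi,\psi\rangle\le\|\nabla\psi\|^2.$$
For $N>R$ we have
$$A^{2R}\psi=\sum_{m=R}^{N-1}A^m\varphi_m+A^{2N}\psi,$$
and hence
$$V_x(A^{2R}\psi)^{1/2}\le\sum_{m\ge R}K_m(x)^{1/2}\|\varphi_m\|+K_{2N}(x)^{1/2}\|\psi\|.$$
If $K(x)<\infty$, the last term tends to $0$ as $N\to\infty$. Cauchy--Schwarz concludes the proof.
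\end{proof}

\begin{proof}[Proof of Proposition \ref{PropCircle}]
Let $R\ge3$ be an integer, to be chosen below, and let $\bar K$ be the mean of the function $K$ of Lemma \ref{LemSmoothing}. For a unit vector $e$ at $p$, put $x_j=\exp_p(je)$ for $0\le j\le R$. Define
$$\hat K(p)=\E_e\sum_{j=0}^RK(x_j),$$
with $e$ uniformly distributed. By invariance of the Liouville measure, $\hat K$ has mean $(R+1)\bar K$.

Let $G$ be the set of points $p$ such that $B(p,R+2)$ is embedded and disjoint from $Z$, and $\hat K(p)\le4(R+1)\bar K$. By (2) and Markov's inequality, its complement has area at most $(\frac1{100}+\frac14)|X|+Ce^R$. So $G$ has area at least $|X|/2$ when $g$ is large in terms of $R$.

Fix $p\in G$ and trivialize $W$ over $B(p,R+2)$ by parallel transport. Let $\varphi=A^{2R}\psi$. Then $A\varphi(x_j)$ and $V_{x_j}(\varphi)$ are the mean and the variance of $\varphi$ on $B(x_j,1)$. Two consecutive balls overlap in a set of fixed positive area, so
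$$|A\varphi(x_{j+1})-A\varphi(x_j)|\le C\left(V_{x_j}(\varphi)^{1/2}+V_{x_{j+1}}(\varphi)^{1/2}\right).$$
Put $w=A\varphi(p)$. Let $\eta$ be the law of a uniform point of $B(x_R,1)$, the direction $e$ being uniform as well. Summing along the chain of balls and using Lemma \ref{LemSmoothing}, we find
$$\int|\varphi-w|^2d\eta\le CR\,\E_e\sum_{j=0}^RV_{x_j}(\varphi)\le CR^2\bar K\,\|\nabla\psi\|^2.$$
The circle of radius $R$ has length $2\pi\sinh R$, so $\eta$ has density at most $Ce^{-R}$. Thus
$$\int|\psi-\varphi|^2d\eta\le CRe^{-R}\|\nabla\psi\|^2.$$
Altogether,
$$\int|\psi-w|^2d\eta\le C\left(R^2\kappa^R+Re^{-R}+R^2\,\frac{r+\log g}g\right)\|\nabla\psi\|^2.$$
Choose $R$ large and then $c$ small, so that the factor on the right is at most $\varepsilon^2$. The measure $\eta$ is invariant under rotations about $p$. It is therefore a mixture of uniform measures on circles, whose radii lie in $[R-1,R+1]$. One of these circles has the required property.
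\end{proof}

\section{From large circles to cup products}\label{SecCup}

We now prove Theorem \ref{ThmCup}. An absolute constant $\varepsilon$ will be fixed in Lemma \ref{LemDistance}. Let $R$ and $c$ be given by Proposition \ref{PropCircle}, with $c$ so small that Lemma \ref{LemCurves} applies for $g\ge1/c$. We let $\mathcal U$ be the set of pointed curves $(X,D)$ such that $X$ satisfies (1) and (2), and $D$ has diameter $<1$. It is open and non-empty.

\subsection{Flat metrics}

We use the theorem of Mehta and Seshadri \cite{MS} (see also \cite{Biquard,Simpson}): a stable parabolic bundle of degree $0$ has a flat Hermitian metric outside the marked points. Near each marked point, in a local coordinate $z$, there is an orthogonal holomorphic frame adapted to the flag, whose vectors have norms $|z|^{\alpha_j}$, the $\alpha_j$ being the weights.

Choose $q\notin D$ and put $Z=D\cup\{q\}$. Tensor $Q$ with a parabolic line bundle $\O(kq)$ whose weight $\alpha$ at $q$ satisfies $k+\alpha=-\mu(Q)$, and apply the theorem. We get a flat metric on $Q$ over $X\setminus Z$, in which a local frame of $Q$ at $q$ has norm of order $|z|^{-\mu(Q)}$. Do the same for $F$. Over $X\setminus Z$, the bundle $\Hom(Q,F)$ is now a flat unitary bundle $W$ as in section \ref{SecWalk}.

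{\it Local holomorphic sections of $\Hom(Q,F)$ are bounded near $Z$.} At points of $D$, this is the definition of a parabolic morphism. At $q$, their norm is $O(|z|^{\mu(Q)-\mu(F)})$, and $\mu(F)\le\mu(Q)$.

Let $\mathcal S$ be the space of smooth sections of $W$ that are holomorphic and bounded near $Z$.

\begin{lemma}\label{LemStokes}
Every $\psi\in\mathcal S$ satisfies $\|\nabla\psi\|^2=2\|\db\psi\|^2<\infty$.
\end{lemma}

\begin{proof}
Since $W$ is flat and unitary, the density $|\partial\psi|^2-|\db\psi|^2$ is a constant multiple of $d\langle\nabla\psi,\psi\rangle$. Near a point of $Z$, take a multivalued flat orthonormal frame that diagonalizes the local monodromy. The components of $\psi$ have the form $z^\alpha h(z)$, with $\alpha\ge0$ and $h$ holomorphic. Such functions have finite energy, and the integral of $\langle\nabla\psi,\psi\rangle$ over a small circle tends to $0$ with the radius. Stokes' formula gives $\|\partial\psi\|=\|\db\psi\|$.
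\end{proof}

\subsection{One point}

Let $G$ be the set given by Proposition \ref{PropCircle}, and let $p\in G$. On $B(p,R+2)$ we use a flat trivialization of $W$ and a Poincar\'e coordinate $z$ centred at $p$, so that $|z|<1$. Fix once and for all a smooth function $\chi(z)$, equal to $1$ near $p$ and compactly supported in $B(p,1)$. For $N\in W_p$, consider the smooth $(0,1)$-form
$$\beta_{p,N}=\frac Nz\,\db\chi.$$
We have $\|\beta_{p,N}\|=c_0|N|$ for an absolute constant $c_0$.

\begin{lemma}\label{LemDistance}
There are absolute constants $\varepsilon,\delta>0$ such that
$$\|\beta_{p,N}-\db\psi\|\ge\delta\|\beta_{p,N}\|$$
for all $p\in G$, $N\in W_p$ and $\psi\in\mathcal S$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_{p,N}$, and suppose that $\|\beta-\db\psi\|<\delta\|\beta\|$ with $\delta\le1$. Then $N\ne0$, and Lemma \ref{LemStokes} gives $\|\nabla\psi\|\le2\sqrt2\,c_0|N|$.

Let $w$ and a circle $\Gamma$ be given by Proposition \ref{PropCircle}. The disc $\Delta$ bounded by $\Gamma$ contains the support of $\chi$. By Stokes' formula,
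$$\oint_\Gamma(\psi-w)\,dz=\int_\Delta\beta\wedge dz+\int_\Delta(\db\psi-\beta)\wedge dz.$$
The first term on the right is $-2\pi iN$. The $L^2$-norm of a $1$-form is conformally invariant, and $\Delta\subset\{|z|<1\}$. Hence $dz$ has norm at most $\sqrt{2\pi}$ on $\Delta$, and the second term has norm at most $\sqrt{2\pi}\,\delta c_0|N|$. Fix $\delta$ so that this is at most $\pi|N|$.

The left side then has norm at least $\pi|N|$. As $\Gamma$ has Euclidean length less than $2\pi$, the mean of $|\psi-w|$ on $\Gamma$ is at least $|N|/2$. But this mean is at most $2\sqrt2\,c_0\varepsilon|N|$, which is a contradiction for $\varepsilon=1/(6c_0)$.
\end{proof}

\subsection{Many points}

\begin{proof}[Proof of Theorem \ref{ThmCup}]
Remove from $G$ the finitely many zeros of $\theta$. In what remains, choose a maximal family $p_1,\dots,p_k$ of points at mutual distances at least $2$. The balls $B(p_i,2)$ cover a set of area at least $|X|/2$, so $k\ge c_1g$ for an absolute constant $c_1>0$.

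Let $e_i$ be a holomorphic frame of $\Lambda$ on $B(p_i,1)$. Put $N_i=\theta(e_i)(p_i)\ne0$ and $\beta_i=\beta_{p_i,N_i}$, and scale $e_i$ so that $\|\beta_i\|=1$. The forms $\beta_i$ have disjoint supports, so they are orthonormal. In the coordinate at $p_i$,
$$\theta\left(\frac{e_i}z\,\db\chi\right)-\beta_i=\db\left(\chi\,\frac{\theta(e_i)-N_i}z\right),$$
and the section in the last parentheses is smooth. So the Dolbeault class of $\beta_i$ lies in the image of $\theta_*$.

In the Hilbert space of $W$-valued $(0,1)$-forms, let $\Pi$ be the orthogonal projection onto $(\db\mathcal S)^\perp$. Lemma \ref{LemDistance} gives $\|\Pi\beta_i\|\ge\delta$. The Gram matrix of the vectors $\Pi\beta_i$ thus has trace at least $k\delta^2$, while its eigenvalues are at most $1$. Its rank is therefore at least $k\delta^2$.

Suppose that a linear combination of the $\beta_i$ is zero in $H^1(X,\Hom(Q,F))$. It equals $\db\psi$ for a smooth section $\psi$ of $\Hom(Q,F)$ on $X$. This section is holomorphic near $Z$, hence belongs to $\mathcal S$, and the combination is killed by $\Pi$. It follows that $\theta_*$ has rank at least $k\delta^2\ge c_1\delta^2g$. Decreasing $c$ so that $3c\le c_1\delta^2$ finishes the proof.
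\end{proof}

\section{From cup products to isomonodromy}\label{SecIso}

We return to a parabolic connection $(E,\nabla)$. A subbundle $Q\subset E$ has a second fundamental form
$$\theta_Q:T_X(-D)\to\Hom(Q,E/Q),\qquad\theta_Q(\xi)s=\nabla_\xi s\bmod Q.$$
It takes values in parabolic morphisms because the residues preserve the flags. It vanishes if and only if $Q$ is invariant. We identify the tangent space of $T_{g,n}$ at $t$ with $H^1(X_t,T_{X_t}(-D_t))$.

The following lemma is the obstruction calculation of \cite{BHH,LL}. We include the proof.

\begin{lemma}\label{LemObstruction}
Let $Y\subset T_{g,n}$ be a locally closed complex submanifold. For almost every $t\in Y$, every subbundle $Q\subset E_t$ extends to a family of subbundles over a neighbourhood of $t$ in $Y$, and $(\theta_Q)_*$ vanishes on $T_tY$.
\end{lemma}

\begin{proof}
Stratify the relative Quot spaces over $Y$. The pairs $(t,Q\subset E_t)$ are then parametrized by countably many complex manifolds $S\to Y$, on each of which $Q$ meets the subspaces of the flags in constant dimensions. By Sard's theorem, almost every $t$ is a regular value of all these maps. For such $t$, a local section of $S\to Y$ extends any given $Q$.

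Let $(\mathcal X,\mathcal D)$ be the family of pointed curves over this neighbourhood, $\mathcal E$ the isomonodromic bundle and $\mathcal Q\subset\mathcal E$ the subbundle. The flat logarithmic connection on $\mathcal E$ gives a second fundamental form for all vector fields tangent to $\mathcal D$. Such fields preserve the subsheaves of $\mathcal E$ defined by the flags. As the intersection dimensions are constant, this form restricts on $X_t$ to a morphism with values in parabolic morphisms $Q\to E_t/Q$.

In other words, $\theta_Q$ extends to the middle term of the sequence
$$0\to T_{X_t}(-D_t)\to T_{\mathcal X}(-\log\mathcal D)|_{X_t}\to T_tY\otimes\O\to0.$$
So $(\theta_Q)_*$ kills the image of the connecting map, which is the Kodaira--Spencer inclusion of $T_tY$.
\end{proof}

\begin{lemma}\label{LemRank}
Let $(X,D)\in\mathcal U$ and $r\le cg$. Assume that the connection $(E,\nabla)$ is stable and the bundle $E$ is not, or that the connection is semistable and the bundle is not. Then $(\theta_Q)_*$ has rank at least $2cg$ for some subbundle $Q\subset E$.
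\end{lemma}

\begin{proof}
Among the proper non-zero subbundles of maximal slope, choose $Q$ of minimal rank. It is stable. In the first case $\mu(Q)\ge\mu(E)$, and in the second $\mu(Q)>\mu(E)$. In both cases $Q$ is not invariant, so $\theta_Q\ne0$.

Every subbundle of $H=E/Q$ has slope at most $\mu(Q)$, since this is true of its preimage in $E$. Refining the Harder--Narasimhan filtration, we get
$$0=H_0\subset H_1\subset\dots\subset H_m=H$$
with stable quotients $F_i=H_i/H_{i-1}$ satisfying $\mu(F_i)\le\mu(Q)$.

Let $j$ be the smallest index such that $\theta_Q$ takes values in $\Hom(Q,H_j)$. Its projection to $\Hom(Q,F_j)$ is non-zero, and $\rk Q+\rk F_j\le r$. By Theorem \ref{ThmCup}, the map
$$H^1(X,T_X(-D))\to H^1(X,\Hom(Q,H_j))$$
has rank at least $3cg$, because this is true after composing with the projection.

Exact sequences of parabolic bundles split locally, so $\Hom(Q,\cdot)$ is exact. The kernel of
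$$H^1(X,\Hom(Q,H_j))\to H^1(X,\Hom(Q,H))$$
therefore has dimension at most $h^0(\Hom(Q,H/H_j))$. By stability and the slope inequalities, $h^0(\Hom(Q,F_i))\le1$ for each $i$. So this kernel has dimension at most $m\le r\le cg$, and $(\theta_Q)_*$ has rank at least $3cg-cg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $Y$ be the set of $t$ for which $E_t$ is not stable (resp. not semistable). By the usual boundedness of destabilizing subsheaves and properness of Quot spaces, $Y$ is a closed analytic subset of $T_{g,n}$.

Apply Lemma \ref{LemObstruction} to the smooth part of an irreducible component of $Y\cap\mathcal U$. At almost every point, its tangent space is killed by all the maps $(\theta_Q)_*$. By Lemma \ref{LemRank}, one of these maps has rank at least $2cg$. So the component has codimension at least $2cg$. Since $\mathcal U$ is non-empty, $Y$ is a proper subset.
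\end{proof}

\section{Proofs of the complements}\label{SecProofComplements}

\begin{proof}[Proof of Corollary \ref{CorSegre}]
The set of $t$ where the inequality fails is closed and analytic, for the same reason as above. So it suffices to find one $t$ where it holds. Take $t_0\in\mathcal U$ as in Lemma \ref{LemObstruction}, applied to $Y=\mathcal U$. Suppose that a subbundle $F\subset E_{t_0}$ of rank $k$ has
$$s:=k\deg E_{t_0}-r\deg F<cg.$$
It extends to a family $F_t$ near $t_0$. Let $d\ge0$ be the smallest integer with $d(r-k)>s$. Then $d(r-k)<2cg$.

Mark $d$ more points $q_1,\dots,q_d$, so that the whole set of marked points still has diameter $<1$. Choose a line $\ell_i$ in the fibre of $F$ at $q_i$. Give these lines a weight $\alpha<1$ with $\alpha d(r-k)>s$, all other weights being zero. The residues at the $q_i$ vanish and $\nabla$ is irreducible, so this is a stable parabolic connection.

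Deform it over $T_{g,n+d}$. Near the initial point, the conditions that $\ell_i$ lie in the fibre of $F_t$ at $q_i$, for all $i$, are given by $d(r-k)$ equations. Where they hold, $F_t$ destabilizes the parabolic bundle, since
$$k(\deg E_t+d\alpha)-r(\deg F_t+d\alpha)=s-\alpha d(r-k)<0.$$
So the non-stable locus has codimension less than $2cg$ at a point of $\mathcal U\subset T_{g,n+d}$. This contradicts Theorem \ref{ThmMain}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorVHS}]
We argue as in \cite{LL}. Take the Deligne extension of $\mathbb V$ whose residues have eigenvalues with real parts in $[0,1)$, and use these real parts as weights. By the residue formula, every invariant subbundle has parabolic degree $0$. The connection is thus semistable, and by Theorem \ref{ThmMain} the parabolic bundle $E_t$ is semistable outside a proper closed analytic subset.

On the other hand, a polarizable complex variation of Hodge structure with non-unitary monodromy has a step of its Hodge filtration of positive parabolic degree (\cite{Simpson}, \cite[\S4]{LL}). So $E_t$ is not semistable at any $t$ where $\mathbb V$ underlies such a variation.
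\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGeneral}]
Put $W=\Hom(Q,F)$. If the global sections of $W^*\otimes K_X$ do not generate it generically, they all annihilate some line subbundle $\Lambda\subset W$. By Serre duality, $H^1(\Lambda)\to H^1(W)$ is then zero. Theorem \ref{ThmCup} excludes this for curves in $\mathcal U$.

If $\mu(Q)-\mu(F)>1$, then $H^0(W(p))=0$ for all $p$, and $W^*\otimes K_X$ is globally generated on any curve. After twisting $Q$ and $F$ by a common line bundle, the remaining pairs have finitely many possible ranks and degrees, so they form a bounded family over $M_g$. Generic global generation is a constructible condition. Hence the curves carrying a counterexample form a constructible subset of $M_g$. This subset misses a non-empty open set for the complex topology, so it is not Zariski dense.
\end{proof}

\end{document}
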